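\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\CK}{\mathcal{CK}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\half}{\frac{1}{2}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
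\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\newtheorem{exe}[lemma]{Example}

\begin{document}

\title{Superconformal algebras and free loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The superconformal algebras are the analogues, on the supercircles $S^{1|N}$, of the Lie algebra of vector fields on the circle. We compute their cohomology in all degrees, leaving aside only the divergence-free algebras with $N\geq3$ and rational parameter. The answer is given by the free loop space of a sphere or of a product of two spheres. The proof localizes cochains on the cone of supercharges of square zero. It also gives the cohomology of the formal contact superalgebras in dimension $2n+1|N$, for $N\geq2n+3$, and of the exceptional superalgebra $E(1|6)$.
\end{abstract}

\section{Introduction}

\subsection{The third transvectant and the Gelfand--Fuks theorem: recapitulation}

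Let $\Vect(S^1)$ be the Lie algebra of complex vector fields $f(x)\,\partial_x$ on $S^1=\bbR/\bbZ$. The expression $fg'''-f'''g$ is a projectively invariant bilinear operator from vector fields to 1-forms. It is Gordan's third transvectant, renormalized at a resonant value of the weights. Its integral
$$
\alpha(f,g)=\int_{S^1}(fg'''-f'''g)\,dx
$$
is the 2-cocycle that defines the Virasoro algebra.

Gelfand and Fuks \cite{GF1} found the non-trivial cocycles with any number of arguments. They proved that
\begin{equation}
\label{GFeq}
H^*(\Vect(S^1))=\bbC[\alpha]\otimes\Lambda(\beta)\cong H^*(\cL S^3),
\qquad \deg\alpha=2,\quad\deg\beta=3.
\end{equation}
Here $\cL Y$ is the space of free loops in $Y$, and all cohomology has coefficients in $\bbC$. The sphere $S^3$ appears because it has the same cohomology as the Lie algebra of formal vector fields on the line.

\subsection{The superconformal algebras}
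\label{Def}

Gargoubi and Ovsienko \cite{GO} studied transvectants on $S^{1|1}$ and their relation to the contact superalgebra $\cK(1)$. They pointed to the list of superconformal algebras as the natural range for such a theory. Our subject is the analogue of (\ref{GFeq}) for this list.

It is convenient to describe all of these algebras in one way. Let $U$ be a finite-dimensional complex superspace. Suppose that the $U$-valued functions on the line form a Lie superalgebra whose bracket is a bidifferential operator with constant coefficients. Let $\sigma$ be an even diagonalizable automorphism of $U$ preserving the bracket. Assume that some even $\sigma$-fixed vector $e\in U$ satisfies $[e,f]=f'$. Put
\begin{equation}
\label{Loop}
\fg=\{f:\bbR\to U\mid f(x+1)=\sigma f(x)\},\qquad L=U[x].
\end{equation}
We treat two versions of $\fg$ at once. In the \textit{smooth} version, functions are smooth and cochains are continuous. In the \textit{Laurent} version, functions are finite sums of exponentials and cochains are arbitrary. We call $L$ the \textit{formal algebra} of $\fg$. Its complex $C(L)$ consists of the cochains depending on finitely many Taylor coefficients at $x=0$.

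Let $\xi_1,\ldots,\xi_N$ be odd coordinates, and let $\Lambda^k$ be the space of their homogeneous polynomials of degree $k$. The list is as follows \cite{KvdL,CK,GLS}.

\medskip
a) $\cW(N)$ consists of all vector fields, with $\sigma=1$. Its formal algebra is $W(1|N)$.

b) $\cK(N)$ consists of the contact vector fields. In terms of generating functions $f(x,\xi)$, the bracket is
\begin{equation}
\label{Br}
[f,g]=fg'-f'g-\frac{(-1)^{|f|}}{2}\sum_i\overline{D}_i(f)\,\overline{D}_i(g),
\qquad \overline{D}_i=\partial_{\xi_i}-\xi_i\partial_x.
\end{equation}
The formal algebra is $K(1|N)$, and $\sigma\in\mathrm{O}(N,\bbC)$. The values $\sigma=\pm1$ give the Ramond and Neveu--Schwarz forms. For even $N$, the condition $\det\sigma=-1$ gives the twisted form. For $N=4$ and $\det\sigma=1$ the algebra is not simple: the kernel $\cK'(4)$ of the Berezin integral is a simple ideal of codimension one. One has $\cW(0)=\cK(0)$ and, for $\sigma=1$, $\cW(1)\cong\cK(2)$.

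c) $\cS(N;\gamma)$, where $N\geq2$ and $\gamma\in\bbC$, consists of the divergence-free fields $f\partial_x+\sum g_i\partial_{\xi_i}$ such that $f$ has no component in $\Lambda^N$. The automorphism $\sigma$ multiplies a field of degree $b$ in $\xi$ by $\exp(2\pi i\gamma b/N)$. The divergence $\mathrm{div}_\xi$ in the odd variables has image $\Lambda^{<N}$, so a choice of homogeneous right inverse puts this algebra in the form (\ref{Loop}), with $U=\Lambda^{<N}\oplus\ker\mathrm{div}_\xi$. The formal algebra is $S'(1|N)$.

d) $\CK(6)$ is a subalgebra of $\cK(6)$, with $\sigma\in\mathrm{SO}(6,\bbC)$. Let $*$ be the Hodge operator and $\Lambda^3_+$ one of its two eigenspaces in $\Lambda^3$. The elements are
\begin{equation}
\label{CKeq}
f_0+f_1+f_2+f_3+c_2*f_2'+c_1*f_1''+c_0*f_0''',
\end{equation}
where $f_k$ takes values in $\Lambda^k$, $f_3$ takes values in $\Lambda^3_+$, and $c_0,c_1,c_2$ are certain constants whose values we will not need. Thus $U=\Lambda^0\oplus\Lambda^1\oplus\Lambda^2\oplus\Lambda^3_+$. The formal algebra is the exceptional superalgebra $E(1|6)$.

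\subsection{Comments}

The completeness of this list is the Kac--van de Leur conjecture. See \cite{CLY} for a recent proof in the setting where the Virasoro element $L_0$ acts diagonally; we do not use it.

The second cohomology of the superconformal algebras is known \cite{KvdL,GLS}: central extensions exist only for a few small values of $N$. The cohomology of the formal algebras $W(m|n)$ is known in all degrees, by the work of Fuks and Leites \cite{FL}, Astashkevich and Fuchs \cite{AF} and Pimenov \cite{Pim}. For other formal algebras there are computer calculations in low degrees \cite{Kor}. We claim no novelty for $W(1|N)$ or for the contact algebras with $N\leq2$ (cf. \cite{Fuk}). We know of no earlier computation in all degrees for the contact series, the divergence-free series or the exceptional algebra, either formal or on the circle.

The elements $Q$ with $[Q,Q]=0$, and the cohomology of $\ad Q$, are a standard tool for finite-dimensional Lie superalgebras, after Gruson \cite{Gru} and Duflo and Serganova \cite{DS}. They also underlie the pure spinor formalism \cite{ESW}. We borrow this idea. The passage from formal to global vector fields goes back to Gelfand and Fuks \cite{GF2}, Haefliger \cite{Hae} and Bott and Segal \cite{BS}; for algebraic vector fields see Hennion and Kapranov \cite{HK}. Theorem \ref{Hoch} below is a twisted super version of this principle in dimension one. We prove it by combining the diagonal filtration of \cite{GF2} with Chen's iterated integrals \cite{Che}.

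\subsection{The main results}

\begin{theorem}
\label{Main}
In both the smooth and the Laurent versions, there is an isomorphism of graded algebras $H^*(\fg)\cong H^*(\cL Y)$, where $Y$ is given by the table
$$
\begin{array}{l|l|l}
\fg&\hbox{conditions}&Y\\ \hline
\cK(N)&N\leq2&S^3\\
\cK(N)&N\geq3\ \hbox{odd}&S^{2N-3}\\
\cK(N)&N\geq4\ \hbox{even},\ \det\sigma=1&S^{N-2}\times S^{N-1}\\
\cK(N)&N\geq4\ \hbox{even},\ \det\sigma=-1&S^{2N-5}\\
\cW(N)&N\geq2&S^{2N-1}\\
\cS(N;\gamma)&N=2\ \hbox{or}\ \gamma\notin\bbQ&S^{2N-1}\\
\CK(6)&&S^5\times S^7
\end{array}
$$
Moreover, $H^*(\cK'(4))\cong H^*(S^2)\otimes\bbC[\zeta]\otimes H^*(\cL S^3)$, where $\deg\zeta=2$.
\end{theorem}

This gives all the Betti numbers, since the Poincar\'e series of $\cL S^k$ is
$$
\frac{1+t^k}{1-t^{k-1}}\quad(k\ \hbox{odd}),
\qquad
1+\frac{t^{k-1}+t^k}{1-t^{2k-2}}\quad(k\ \hbox{even}).
$$

\begin{exe}
a) The space $H^2(\fg)$ has dimension 1 if $Y=S^3$, dimension 2 for the untwisted $\cK(4)$ and dimension 3 for $\cK'(4)$. It vanishes in the other cases of the table. These are the known numbers of central extensions. An algebra of the table thus has a central charge exactly when $\pi_3(Y)\otimes\bbQ\neq0$.

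b) For larger $N$, the pattern (\ref{GFeq}) reappears in higher degrees. For odd $N\geq3$, the algebra $H^*(\cK(N))$ is free on two generators, of degrees $2N-4$ and $2N-3$. The algebra $H^*(\CK(6))$ is free on four generators, of degrees $4,5,6,7$.
\end{exe}

The main step is the formal computation, which is not limited to one even variable. Let $K(2n+1|N)$ be the algebra of polynomial contact vector fields in dimension $2n+1|N$, again with cochains of finite order at the origin. Denote by $V_2$ the Stiefel manifold of orthonormal 2-frames.

\begin{theorem}
\label{Form}
There are isomorphisms of graded algebras
\begin{align*}
H^*(K(2n+1|N))&\cong H^*(V_2(\bbR^N))\qquad\hbox{for }N\geq2n+3,\\
H^*(E(1|6))&\cong H^*(V_2(\bbC^4)),\\
H^*(S'(1|2))&\cong H^*(S^3).
\end{align*}
\end{theorem}

The second step applies to every algebra of the form (\ref{Loop}). Denote by $HH(C,\sigma)$ the twisted Hochschild homology of a differential algebra $C$; its definition is recalled in Section \ref{Iter}.

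\begin{theorem}
\label{Hoch}
For $\fg$ and $L$ as in (\ref{Loop}), in either version, there is an isomorphism of graded algebras $H^*(\fg)\cong HH(C(L),\sigma)$.
\end{theorem}

\subsection{Open problems}

For $\cS(N;\gamma)$ with $N\geq3$ and rational $\gamma$, our answer is incomplete. Theorem \ref{Hoch} holds, but we determine only a part of the cohomology of $S'(1|N)$. This suffices in degrees less than half the denominator of $\gamma$, see Remark \ref{Rat}. We also leave open the formal contact superalgebras with $n\geq1$ and $1\leq N\leq2n+2$. Finally, one would like closed formulas for the new generators in terms of multilinear supertransvectants.

\section{The cone of square-zero supercharges}
\label{Cone}

In this section we show that, when there are enough odd coordinates, the cohomology of a formal algebra can be computed on a finite-dimensional cone.

\subsection{The setting}

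Let $L=\bigoplus_{k\geq-2}L_k$ be a graded Lie superalgebra with finite-dimensional components, such that $L_{-2}$ is even. The complex $C=C(L)$ is the free supercommutative algebra on the graded dual of $L$ with reversed parity. So the generators dual to even elements anticommute, and those dual to odd elements commute. A generator dual to $L_k$ has \textit{degree} 1 and \textit{weight} $k$. The differential $d$ preserves the weight. If the grading derivation is inner, all of the cohomology has weight zero.

Let $V$ be the odd part of $L_{-1}$, and assume $m=\dim V\geq1$. The dual generators $\eta_1,\ldots,\eta_m$ are coordinates on $V$. Put
$$
\fn=V\oplus[V,V],\qquad \fa=(L_0)_{\rm even},\qquad
\cN=\{Q\in V\setminus0\mid[Q,Q]=0\}.
$$
We make two assumptions.
\begin{itemize}
\item[(A)] Either $[V,V]=0$, or $\dim[V,V]=1$ and the bracket is a non-degenerate form on $V$. In particular, $\cN$ is smooth.
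\item[(B)] For each $Q\in\cN$, the cohomology of the operator $\ad Q:L\to L$ is even and has weight zero.
\end{itemize}
The excess of odd coordinates is measured by the number
$$
\nu=m-\dim(L_{-1})_{\rm even}-2\dim L_{-2}.
$$

\subsection{Removing the origin}

Grade $C$ by $r=\hbox{degree}+\hbox{weight}$. In weight zero this is the usual degree. The $\eta_i$ have $r=0$, and all other generators with $r\leq0$ anticommute. Therefore each $C^r$ is a free $\bbC[V]$-module of finite rank, and $C^r=0$ for $r\ll0$. The derivation $d$ extends to localizations. We obtain a sheaf $\cC$ of differential algebras on $V\setminus0$, in the Zariski topology.

\begin{lemma}
\label{Orig}
There is an exact sequence preserving the weights,
\begin{equation}
\label{LES}
\cdots\to H^r(P)\to H^r(C)\to\bbH^r(V\setminus0,\cC)\to H^{r+1}(P)\to\cdots,
\end{equation}
where the complex $P$ has only weights $\geq\nu$. The map to the hypercohomology is multiplicative.
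\end{lemma}

\begin{proof}
Consider the augmented \v{C}ech complex
$$
C\to\bigoplus_iC[\eta_i^{-1}]\to\cdots\to C[(\eta_1\cdots\eta_m)^{-1}].
$$
It is exact except at the last term, since $C$ is free over $\bbC[V]$. Let $P$ be the last cokernel, with degrees raised by $m$. This gives (\ref{LES}), in which the map to the hypercohomology is restriction of sections.

A basis of $P$ consists of the products $\eta_1^{-a_1}\cdots\eta_m^{-a_m}\,c$, where all $a_i\geq1$ and $c$ is a monomial in the other generators. The first factor has weight at least $m$. Each generator of negative weight occurs in $c$ at most once. So the total weight is at least $\nu$.
\end{proof}

\subsection{Reduction to the cone}

For $Q\in\cN$, put $\fh_Q=[Q,(L_1)_{\rm odd}]\subset\fa$. The Lie algebra $\fa$ acts on $\cN$, so $\cO_\cN\otimes\Lambda\fa^*$ carries the Chevalley--Eilenberg differential.

\begin{lemma}
\label{Red}
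The spaces $\fh_Q$ form a vector bundle $\fh$ on $\cN$. The sheaves $\cA^p=\Lambda^p(\fa/\fh)^*$ form a subcomplex of $\cO_\cN\otimes\Lambda\fa^*$, and
$$
\bbH^*(V\setminus0,\cC)\cong\bbH^*(\cN,\cA)
$$
as algebras. If $\ad Q$ is acyclic on $L$ for all $Q\in\cN$, then $\cA$ is the algebraic de Rham complex of $\cN$.
\end{lemma}

\begin{proof}
By (A), the cohomology of $\ad Q$ on $\fn$ is the tangent space $T_Q\cN\subset V$, which is odd and has weight $-1$. By (B) and the long exact sequence, the cohomology on $L/\fn$ is even and has weight zero. Since $[Q,\fa]\subset V$, it equals $\fa/\fh_Q$, and we have an exact sequence
\begin{equation}
\label{Anch}
0\to H(L,\ad Q)\to\fa/\fh_Q\to T_Q\cN\to0.
\end{equation}
Regard $\cO_\cN\otimes L/\fn$ as a complex of vector bundles. At a term where all fibres are exact, the ranks of the two adjacent maps are lower semicontinuous and have constant sum. They are therefore locally constant. Every map is adjacent to such a term, so the complex splits locally and $\fh$ is a vector bundle.

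Let $F^p\cC$ be the $p$-th power of the ideal generated by $(L/\fn)^*$. This is the Hochschild--Serre filtration of the subalgebra $\fn$, and it is finite on each $\cC^r$. The quotient $\gr^p\cC$ is the localized complex $C(\fn;M_p)$, where $M_p$ is the space of polynomials of degree $p$ in the generators $(L/\fn)^*$. Its differential is $\cO$-linear.

We claim that the projection
\begin{equation}
\label{Proj}
\gr^p\cC\to\cO_\cN\otimes M_p
\end{equation}
is a quasi-isomorphism, where the differential on the right at the point $Q$ is induced by $\ad Q$. If $[V,V]=0$, it is an isomorphism. Otherwise, let $\varepsilon$ be the generator dual to $[V,V]$. Its differential $q$ in $C(\fn)$ is an equation of $\cN$. The kernel of (\ref{Proj}) is $(\varepsilon\,\cO\oplus q\,\cO)\otimes M_p$. The component of the differential from the first summand to the second is bijective, so the kernel is acyclic.

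Symmetric powers commute with the cohomology of a locally split complex. Hence $\gr^p\cC$ has a single cohomology sheaf, namely $\cA^p$, in degree $r=p$.

Restrict cochains to the subalgebra $\fa\oplus\fn$ and, if $[V,V]\neq0$, divide by $(\varepsilon,q)$. This defines a filtered map of differential algebras
$$
\rho:\cC\to\cO_\cN\otimes\Lambda\fa^*.
$$
On the cohomology of $\gr^p$ it induces the inclusion of $\cA^p$. So the first page of the spectral sequence of $F$ is the single row $\cA$, with the Chevalley--Eilenberg differential. Consider the differential subalgebra
$$
\cC_1^r=\{c\in F^r\cC^r\mid dc\in F^{r+1}\cC^{r+1}\}.
$$
It is the zeroth step of the shifted filtration $\mathrm{Dec}\,F$, whose graded quotients are quasi-isomorphic to the rows of the first page \cite[\S1.3]{Del}. Since only one row is non-zero, both $\cC_1\subset\cC$ and $\rho:\cC_1\to\cA$ are quasi-isomorphisms. Both are multiplicative.

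If $\ad Q$ is acyclic, then (\ref{Anch}) identifies $\fa/\fh$ with $T\cN$ through the action of $\fa$. The Chevalley--Eilenberg differential then becomes the de Rham differential.
\end{proof}

Algebraic de Rham cohomology agrees with singular cohomology by Grothendieck's theorem, and dilations of the cone act trivially on it. The two lemmas therefore give the following statement.

\begin{proposition}
\label{Loc}
Assume (A), (B) and $\nu>0$. In weights $\leq0$, the algebras $H^*(L)$ and $\bbH^*(\cN,\cA)$ coincide. If $\ad Q$ is acyclic for all $Q\in\cN$, then $H^*(L)$ vanishes in negative weights and equals $H^*(\cN)$ in weight zero. These identifications commute with the graded automorphisms of $L$.
\end{proposition}

\section{Cohomology of the formal algebras}

We now prove Theorem \ref{Form}. Condition (A) is evident in each case, so the work consists in computing the cohomology of $\ad Q$.

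\subsection{General and contact vector fields}
\label{WK}

For $W(1|N)$, give all coordinates weight 1. The space $V$ is spanned by the $\partial_{\xi_i}$, the cone is $V\setminus0$, and $\nu=N-1$. After a linear change of coordinates, $Q=\partial_{\xi_1}$. Multiplication by $\xi_1$ is then a contracting homotopy for $\ad Q$. The grading is inner, so we recover the result of \cite{FL}:
\begin{equation}
\label{Weq}
H^*(W(1|N))\cong H^*(S^{2N-1}),\qquad N\geq2.
\end{equation}

For $K(2n+1|N)$, give $x$ weight 2 and the other coordinates weight 1. The component $L_k$ consists of the generating functions of weight $k+2$, and the grading derivation is $\ad(2x)$. We have $V=\Lambda^1$ and $\nu=N-2n-2$. For $Q\in V$,
\begin{equation}
\label{adQ}
\ad Q=\half\,(\iota_Q+Q\,\partial_x),
\end{equation}
where $\iota_Q$ is contraction with respect to the standard scalar product on $V$. If $\langle Q,\bar Q\rangle=1$, then multiplication by $2\bar Q$ is a contracting homotopy. Thus $H^*(L)\cong H^*(\cN)$ for $N\geq2n+3$.

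A non-zero vector $u+iv\in\bbC^N$ is isotropic if and only if the real vectors $u,v$ are orthogonal and have equal length. So $\cN=V_2(\bbR^N)\times\bbR_{>0}$. This proves the first part of Theorem \ref{Form}.

\subsection{The exceptional algebra}

Give $E(1|6)$ the grading induced from $K(1|6)$. It is inner, $\nu=4$, and $\fa=\bbC\oplus\mathrm{so}(6)$. Let $Q\in\cN$. Choose an isotropic $\bar Q$ with $\langle Q,\bar Q\rangle=1$, and let $E$ be the 4-dimensional orthogonal complement of $Q,\bar Q$. Write $\Lambda^2E=\mathrm{so}(E)=A_1\oplus A_2$, where the two copies of $\mathrm{sl}(2)$ are the eigenspaces of the Hodge operator $*_E$.

The operator $*$ exchanges $Q\bar QE$ and $\Lambda^3E$. It acts on $Q\Lambda^2E$ and $\bar Q\Lambda^2E$ by opposite multiples of $*_E$. With a suitable numbering,
\begin{equation}
\label{Plus}
\Lambda^3_+=QA_1\oplus\bar QA_2\oplus\Gamma,
\end{equation}
where $\Gamma$ is the graph of an isomorphism $Q\bar QE\to\Lambda^3E$.

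\begin{lemma}
The cohomology of $\ad Q$ on $E(1|6)$ is $A_1\subset\fa$.
\end{lemma}

\begin{proof}
Use the coordinates $(f_0,f_1,f_2,f_3)$ of (\ref{CKeq}). By (\ref{adQ}), the operator has the form $\half\iota_Q+\delta\,\partial_x$, where $\delta$ raises the degree in $\xi$ by one and vanishes on $\Lambda^3_+$. For $a\in\Lambda^2$,
$$
\delta(a)=\half\,(Qa+c_2\,\iota_Q*a)=\half\,(1+c\,*)(Qa),
$$
with a constant $c$. This belongs to $\Lambda^3_+$ for all $Q$ and $a$, since (\ref{CKeq}) is a subalgebra. Hence $\half(1+c\,*)$ is the projection onto $\Lambda^3_+$.

Consider first the complex $\Lambda^3_+\to\Lambda^2\to\Lambda^1\to\Lambda^0$ with differential $\iota_Q=\partial/\partial\bar Q$. It is exact at $\Lambda^0$ and $\Lambda^1$. The kernel in $\Lambda^2$ is $QE\oplus A_1\oplus A_2$, and by (\ref{Plus}) the image is $QE\oplus A_2$. The kernel in $\Lambda^3_+$ is $QA_1$. So the cohomology is $A_1\oplus QA_1$.

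Now $(A_1\oplus QA_1)[x]$ is a subcomplex for $\ad Q$, with differential $f(x)\,a\mapsto f'(x)\,Qa$. Its cohomology is $A_1$. The quotient of $U[x]$ by this subcomplex is acyclic, as one sees by filtering by the degree in $x$.
\end{proof}

Thus (B) holds. The subspace $\fh_Q$ is an ideal of the stabilizer of $Q$ in $\fa$, complementary to $A_1$. Such an ideal is unique, because the quotient of the stabilizer by its radical is $A_1\oplus A_2$.

Use a half-spin representation to identify $\fa$ with $\mathrm{gl}(4)$ and $V$ with $\Lambda^2\bbC^4$. Then $Q=u\wedge v$ for some $u,v\in\bbC^4$. Of the two half-spin representations, choose the one in which $A_1$ acts as $\mathrm{sl}(2)$ on the plane spanned by $u,v$. By uniqueness, $\fh_Q$ is the stabilizer of the pair $(u,v)$. By equivariance, the same holds at all points of $\cN$.

The variety $\widetilde\cN$ of linearly independent pairs $(u,v)$ is a principal $\mathrm{SL}(2)$-bundle over $\cN$, and its tangent space at $(u,v)$ is $\fa/\fh_Q$. So $\cA$ is the complex of $\mathrm{SL}(2)$-invariant forms on $\widetilde\cN$. Since $\mathrm{SL}(2)$ is connected and reductive, these forms compute the de Rham cohomology over each affine open subset of $\cN$. Therefore $\bbH^*(\cN,\cA)\cong H^*(\widetilde\cN)$, all in weight zero. The variety $\widetilde\cN$ retracts onto $V_2(\bbC^4)$. Proposition \ref{Loc} gives the second part of Theorem \ref{Form}.

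\subsection{Divergence-free vector fields}

The algebra $S'=S'(1|N)$ and its cochains have a bidegree $(a,b)$, counting $x$ and $\xi$. The field $Nx\,\partial_x+\sum\xi_i\partial_{\xi_i}$ belongs to $S'$. So the cohomology is a sum of components $H_{(k)}$ of bidegree $(-k,Nk)$, where $k\in\bbZ$. The next statement completes the proof of Theorem \ref{Form}.

\begin{proposition}
\label{Sprop}
Let $N\geq2$. Then $H_{(k)}=0$ for $k<0$, and $H_{(0)}\cong H^*(S^{2N-1})$. If $N=2$, then $H_{(k)}=0$ for all $k\neq0$.
\end{proposition}

\begin{proof}
Use the weight $w=a+b$, which equals $(N-1)k$ on $H_{(k)}$. Let $S$ be the algebra of all polynomial divergence-free fields. The divergence maps $W(1|N)$ onto $\bbC[x,\xi]$, and $Q=\partial_{\xi_1}$ is acyclic on both spaces. Hence it is acyclic on $S$. By Proposition \ref{Loc}, $H^*(S)_w=0$ for $w<0$ and $H^*(S)_0\cong H^*(S^{2N-1})$.

The ideal $S'\subset S$ is the kernel of the 1-cocycle $\varphi$ that takes the coefficient of $\xi_1\cdots\xi_N\partial_x$. It has weight $N-1>0$, and $C(S')=C(S)/\varphi\,C(S)$. If $N$ is odd, multiplication by $\varphi$ is injective. Then $\varphi\,C(S)$ is acyclic in weights $\leq0$. If $N$ is even, $\varphi\,C(S)$ is a shifted copy of $C(S')$, and we have exact sequences
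$$
H^{j-1}(S')_{w-N+1}\to H^j(S)_w\to H^j(S')_w\to H^j(S')_{w-N+1}.
$$
There are no $j$-cochains of weight less than $-j$, so ascending induction gives $H^j(S')_w=0$ for $w<0$. For either parity of $N$, restriction from $S$ to $S'$ is thus an isomorphism in weights $\leq0$.

For $N=2$, the group of dilations of $\xi$ is the diagonal torus of a group $\mathrm{SL}(2)$ of automorphisms of $S'$. This is the well-known outer symmetry of the small $N=4$ algebra \cite{SS,KLP}. Its Weyl element changes the sign of $b$, so $H_{(k)}\cong H_{(-k)}$.
\end{proof}

\section{From the line to the circle}

In this section we prove Theorem \ref{Hoch}. We write $C=C(L)=\bbC\oplus C^+$, where $C^+$ is the part of positive degree.

\subsection{Iterated integrals}
\label{Iter}

The twisted Hochschild complex $\cH=\bigoplus_kC\otimes(C^+)^{\otimes k}$ is spanned by the symbols $c_0[c_1|\cdots|c_k]$, of degree $\sum\deg c_i-k$. Its differential is the sum, with the usual signs, of $d$ and of the faces
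$$
c_0c_1[c_2|\cdots|c_k],\qquad c_0[\cdots|c_ic_{i+1}|\cdots],\qquad
\sigma(c_k)\,c_0[c_1|\cdots|c_{k-1}].
$$
It is an algebra under the shuffle product, and $HH(C,\sigma)$ is its cohomology. Filtering by $k$ shows that $\sigma$-equivariant quasi-isomorphisms of such algebras $C$ induce isomorphisms on $HH$.

For $c\in C$ and $x\in\bbR$, let $c(x)\in C(\fg)$ be the cochain obtained by applying $c$ to the Taylor series at $x$. The map $c\mapsto c(x)$ is a homomorphism of differential algebras. One has
$$
c(x+1)=(\sigma c)(x),\qquad c(x)'=(\partial c)(x),
$$
where $\partial$ is the derivation of $C$ dual to $\ad e$. By Cartan's formula, $\partial=d\iota+\iota d$, where $-\iota$ is contraction with $e$. Therefore
$$
\widehat c(x)=c(x)+dx\,(\iota c)(x)
$$
defines a homomorphism of differential algebras from $C$ to the $C(\fg)$-valued forms on $\bbR$. Following Chen, put
\begin{equation}
\label{Int}
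I(c_0[c_1|\cdots|c_k])=\pm\int_{0\leq x_1\leq\cdots\leq x_k\leq1}
c_0(0)\,\widehat c_1(x_1)\cdots\widehat c_k(x_k),
\end{equation}
with the Koszul sign. By the Stokes formula, $I:\cH\to C(\fg)$ is a chain map. It is multiplicative, by the decomposition of a product of simplices into shuffles. We will show that it is a quasi-isomorphism.

\subsection{The diagonal filtration}

For $\lambda\in(\bbC^*)^j$, let $\cO_\lambda$ be the space of functions on $\bbR^j$ that are multiplied by $\lambda_a$ under $x_a\mapsto x_a+1$. In the smooth version these functions are smooth, and $\cD_\lambda$ is the continuous dual. In the Laurent version they are finite sums of exponentials, and $\cD_\lambda$ is the full dual. In both cases we call the elements of $\cD_\lambda$ distributions. They form a module over $R_j=\bbC[\partial_1,\ldots,\partial_j]$, acting by transposition.

A \textit{diagonal} of the torus $T^j=(S^1)^j$ is a subtorus defined by some of the equations $x_a=x_b$. For a union $Z$ of diagonals, let $\cD_\lambda(Z)$ be the space of distributions supported on $Z$. In the Laurent version, this means vanishing on $J_Z^n\cO_\lambda$ for some $n$, where $J_Z$ is the ideal of trigonometric polynomials that vanish on $Z$. We need two facts.

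\begin{itemize}
\item[(i)] One has $\cD_\lambda(Z\cap Z')=\cD_\lambda(Z)\cap\cD_\lambda(Z')$ and $\cD_\lambda(Z\cup Z')=\cD_\lambda(Z)+\cD_\lambda(Z')$.
\item[(ii)] A distribution supported on a diagonal $Z_0$ is uniquely a finite sum of transversal derivatives of distributions on $Z_0$. It is supported on $Z\subset Z_0$ if and only if all of the latter are.
\end{itemize}

Fact (ii) is the transversal Taylor expansion, which in the smooth version is Schwartz's structure theorem. In (i), only the formula for the union needs comment. Locally, $Z$ and $Z'$ are unions of linear subspaces, so they are regularly situated in the sense of \L ojasiewicz. A distribution supported on the union of two such sets is a sum of distributions supported on each \cite[Ch.~VII]{Mal}. In the Laurent version, the Artin--Rees lemma shows that the ideals $J_Z^n\cap J_{Z'}^n$ are cofinal with the powers of $J_{Z\cup Z'}$. It remains to note that the annihilator of an intersection of two subspaces is the sum of their annihilators.

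Let $C^+_\mu$ be the $\mu$-eigenspace of $\sigma$, and put $B_\lambda=C^+_{\lambda_1}\otimes\cdots\otimes C^+_{\lambda_j}$. This is a complex of $R_j$-modules, with $\partial_a$ acting on the $a$-th factor. Let $G_j\subset C(\fg)$ be the subcomplex spanned by the constants and the cochains
\begin{equation}
\label{Gj}
\langle u,\;c_1(x_1)\cdots c_i(x_i)\rangle,\qquad
i\leq j,\quad u\in\cD_\lambda,\quad c_a\in C^+_{\lambda_a}.
\end{equation}
Let $\Delta\subset T^j$ be the union of the proper diagonals, and put $\overline\cD_\lambda=\cD_\lambda/\cD_\lambda(\Delta)$.

\begin{lemma}
\label{Gr}
The filtration $G_j$ is exhaustive. For $j\geq1$, formula (\ref{Gj}) induces an isomorphism of complexes
$$
\Big(\bigoplus_\lambda\overline\cD_\lambda\otimes_{R_j}B_\lambda\Big)_{\mathfrak S_j}\cong G_j/G_{j-1}.
$$
\end{lemma}

\begin{proof}
The $q$-linear forms on $\fg$ are distributions on $T^q$ with values in $(U^*)^{\otimes q}$, twisted by the eigenvalues of $\sigma$. In the smooth version this is the kernel theorem. The $q$-cochains are their $\mathfrak S_q$-coinvariants, with the appropriate signs. In the same way,
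\begin{equation}
\label{Cq}
C^q(L)=\big(R_q\otimes(U^*)^{\otimes q}\big)_{\mathfrak S_q},\qquad
\partial=\partial_1+\cdots+\partial_q.
\end{equation}

Let $Z_j\subset T^q$ be the union of the diagonals of dimension at most $j$. By (i) and (ii), $G_j$ corresponds to the distributions supported on $Z_j$. In particular, $G_q$ contains all $q$-cochains.

Distinct $j$-dimensional diagonals meet inside $Z_{j-1}$. By (i), the quotient $\cD(Z_j)/\cD(Z_{j-1})$ is therefore a direct sum over these diagonals, that is, over the partitions of $\{1,\ldots,q\}$ into $j$ blocks. By (ii), the summand of a partition is $\overline\cD_\lambda\otimes_{R_j}R_q$. Here $\partial_a\in R_j$ acts as the sum of the derivatives in the $a$-th block, and $\lambda_a$ is the product of the eigenvalues in that block. Tensor with $(U^*)^{\otimes q}$, take coinvariants, and apply (\ref{Cq}) to each block. This gives the stated bijection. It commutes with $d$ because $c\mapsto c(x)$ does.
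\end{proof}

\subsection{Comparison of the two complexes}

Triangulate $\bbR^j$ by the hyperplanes $x_a\in\bbZ$ and $x_a-x_b\in\bbZ$. Let $\Sigma_\lambda(Z)$ be the chain complex of the preimage of $Z$, modulo the relations saying that the translation $x_a\mapsto x_a+1$ acts by $\lambda_a$. Integration maps it to the complex of currents $\cD_\lambda(Z)\otimes\Lambda(\bbC^j)$. Put $\overline\Sigma_\lambda=\Sigma_\lambda(T^j)/\Sigma_\lambda(\Delta)$.

\begin{lemma}
\label{DR}
The map $\overline\Sigma_\lambda\to\overline\cD_\lambda\otimes\Lambda(\bbC^j)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
It suffices to prove that $\Sigma_\lambda(Z)\to\cD_\lambda(Z)\otimes\Lambda(\bbC^j)$ is a quasi-isomorphism for every union of diagonals $Z$. For the whole torus, this is the de Rham theorem with coefficients in a local system. It also holds in the Laurent version: each non-constant exponential spans an acyclic summand of the de Rham complex, and the constant forms occur only for $\lambda=(1,\ldots,1)$.

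For a single diagonal, (ii) writes the complex of currents as a tensor product. One factor is the complex of currents on that diagonal, which is a torus. The other is the Koszul resolution of $\bbC$ over the ring of transversal derivatives. So this case reduces to the first. For a union, use (i), the Mayer--Vietoris sequences and induction on the number of diagonals.
\end{proof}

\begin{lemma}
\label{Kos}
Pairing currents with $\widehat c_1(x_1)\cdots\widehat c_j(x_j)$ defines a quasi-isomorphism
$$
\big(\overline\cD_\lambda\otimes\Lambda(\bbC^j)\big)\otimes B_\lambda\to\overline\cD_\lambda\otimes_{R_j}B_\lambda.
$$
\end{lemma}

\begin{proof}
The map is $\pi\circ\exp(\sum_adx_a\,\iota_a)$. Here $dx_a$ acts on currents by contraction, $\iota_a$ acts on the $a$-th factor of $B_\lambda$, and the projection $\pi$ kills the currents of positive dimension. We have $[d,\iota_a]=\partial_a$ and $[\partial_a,\iota_b]=0$. So conjugation by the exponential turns the differential on the left into the sum of $d$ and the Koszul differential of the operators $\partial_a\otimes1-1\otimes\partial_a$.

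This Koszul complex has finite length and computes $\mathrm{Tor}^{R_j}(\overline\cD_\lambda,B_\lambda)$, with augmentation $\pi$. By (\ref{Cq}), $C^q(L)$ is a direct summand of a free $\bbC[\partial]$-module for $q\geq1$. Hence $B_\lambda$ is flat over $R_j$, and $\pi$ is a quasi-isomorphism.
\end{proof}

Let $\cH_j\subset\cH$ be the subcomplex spanned by the symbols with at most $j$ entries from $C^+$. Then $I(\cH_j)\subset G_j$ and $\cH_0=G_0=\bbC$. Translations and permutations act freely on the open simplices not lying over $\Delta$. There are two orbits, represented by
$$
0<x_1<\cdots<x_j<1\qquad\hbox{and}\qquad0=x_1<x_2<\cdots<x_j<1.
$$
They correspond to the symbols $1[c_1|\cdots|c_j]$ and $c_1[c_2|\cdots|c_j]$. Modulo $\Delta$, the second simplex has no boundary, and the first has only the faces $x_1=0$ and $x_j=1$. These are the first and the last Hochschild faces. Thus
$$
\cH_j/\cH_{j-1}\cong\Big(\bigoplus_\lambda\overline\Sigma_\lambda\otimes B_\lambda\Big)_{\mathfrak S_j}.
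$$
By (\ref{Int}), the map to $G_j/G_{j-1}$ is induced by the composite of the maps in Lemmas \ref{DR}, \ref{Kos} and \ref{Gr}. So it is a quasi-isomorphism. Both filtrations are exhaustive and bounded below, and Theorem \ref{Hoch} follows.
\qed

\section{Cohomology of the superconformal algebras}

It remains to prove Theorem \ref{Main}. We use the following classical fact \cite{Che,VS}. Let $M$ be a Sullivan model, with generators $y_i$, of a simply connected space $Y$ of finite type. Then $HH(M,1)\cong H^*(\cL Y)$. More precisely, the Hochschild complex is quasi-isomorphic, as an algebra, to the free algebra on the $y_i$ and on generators $\bar y_i$ of degree one less. Here $d\bar y_i=-\overline{dy_i}$, with the bar extended as a derivation.

\subsection{The cases with odd spheres}

The manifold $V_2(\bbR^N)$ is the unit tangent bundle of $S^{N-1}$. For odd $N$ it has the cohomology of $S^{2N-3}$. The group $\mathrm{O}(N,\bbC)$ acts trivially on this cohomology, since the element $-1$ is homotopic to the identity on the cone $\cN$. The manifold $V_2(\bbC^4)$ has the cohomology of $S^5\times S^7$, and $\mathrm{SO}(6,\bbC)$ acts on $E(1|6)$ by inner automorphisms.

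Together with (\ref{Weq}), Proposition \ref{Sprop} and the Appendix, this shows the following. For $\cK(N)$ with $N$ odd or $N\leq2$, for $\cW(N)$, for $\cS(2;\gamma)$ and for $\CK(6)$, the algebra $H^*(L)$ is the exterior algebra $H^*(Y)$, and $\sigma$ acts on it trivially. Choose $\sigma$-fixed cocycles representing the generators. They define an equivariant quasi-isomorphism $H^*(Y)\to C(L)$. Theorem \ref{Hoch} now gives $H^*(\fg)\cong H^*(\cL Y)$.

\subsection{The contact algebras with even $N$}

Let $N\geq4$ be even. Then $H^*(V_2(\bbR^N))\cong H^*(S^{N-2}\times S^{N-1})$. The generator of degree $N-1$ comes from the base $S^{N-1}$, and that of degree $N-2$ restricts to a generator on the fibre. A reflection reverses the orientation of the base and of the fibre over a fixed point. So $\sigma$ multiplies both generators by $\det\sigma$.

Represent them by $\sigma$-eigenvectors $a,b\in C(L)$, of degrees $N-2$ and $N-1$. Choose a $\sigma$-fixed cochain $z$ with $dz=a^2$. We get an equivariant quasi-isomorphism
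$$
M=\bbC[a]\otimes\Lambda(b,z)\to C(L),\qquad dz=a^2,\quad\deg z=2N-5.
$$
If $\det\sigma=1$, we are done, since $M$ is the Sullivan model of $S^{N-2}\times S^{N-1}$.

If $\det\sigma=-1$, we claim that the projection $M\to\Lambda(z)$ induces an isomorphism on $HH(\,\cdot\,,\sigma)$. Filter the Hochschild complexes by the total number of letters $a,b,z$. This filtration is finite in each degree, and on the graded quotients $dz=0$. The homology then factors over the generators, by the K\"unneth formula. For a generator $y$ with $\sigma y=-y$, the factor is computed by the Koszul complex on $y,\bar y$ with $d\bar y=2y$, and so equals $\bbC$. This proves the claim, and $Y=S^{2N-5}$.

\subsection{The ideal $\cK'(4)$}

Let $\fg=\cK(4)$ with $\det\sigma=1$, and let $\fg'=\cK'(4)$. We have just seen that $C(\fg)$ is quasi-isomorphic to the free algebra $\widetilde M$ on $a,b,z,\bar a,\bar b,\bar z$, with
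$$
dz=a^2,\qquad d\bar z=-2a\bar a.
$$
The space $H^1(\fg)$ is spanned by $\bar a$. So this class is represented by a multiple $\varphi$ of the Berezin integral. Adjoin a polynomial variable $\tau$ of degree zero to both algebras, with $d\tau=\varphi$ and $d\tau=\bar a$, respectively. This operation preserves quasi-isomorphisms, as one sees by filtering by the degree in $\tau$.

We have $C(\fg)=C(\fg')\oplus\varphi\,C(\fg')$, with differential $d+\varphi\,\theta$, where $\theta$ is a multiple of the action of $\xi_1\xi_2\xi_3\xi_4$. By (\ref{Br}), the bracket with this element raises the degree in $\xi$ by at least 2. Hence $\theta$ is nilpotent on each $C^q(\fg')$. The operator $\partial_\tau+\theta$ is then surjective on $C(\fg')[\tau]$, with kernel $\exp(-\tau\theta)\,C(\fg')$. So restriction at $\tau=0$ is a quasi-isomorphism $C(\fg)[\tau]\to C(\fg')$.

In $\widetilde M[\tau]$, replace $\bar z$ by the cocycle $\zeta=\bar z+2a\tau$. The contractible pair $\tau,\bar a$ splits off, and we obtain
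$$
H^*(\cK'(4))\cong\bbC[a]/(a^2)\otimes\bbC[\zeta]\otimes\bbC[\bar b]\otimes\Lambda(b),
$$
as claimed.

\subsection{The divergence-free algebras}

Let $\fg=\cS(N;\gamma)$ and $C=C(S'(1|N))$. The Hochschild complex inherits the bidegree of $C$. Its filtration by length has first page $\bigoplus_iH(C)\otimes H(C^+)^{\otimes i}$. By Proposition \ref{Sprop}, $HH(C,\sigma)$ is therefore a sum of components of bidegree $(-k,Nk)$ with $k\geq0$. For the same reason, the component $k=0$ is the Hochschild homology of the subalgebra of $C$ of bidegree $(0,0)$. This subalgebra is fixed by $\sigma$ and has the cohomology of $S^{2N-1}$. So the component $k=0$ is $H^*(\cL S^{2N-1})$.

On the $k$-th component, $\sigma$ acts by $\exp(2\pi i\gamma k)$. The map $I$ takes this action to that of the translation $x\mapsto x+1$ on $H^*(\fg)$. Translations are generated by the inner derivation $\ad e$, so they act trivially, by integration of Cartan's formula. Hence the $k$-th component vanishes unless $\gamma k\in\bbZ$. For $\gamma\notin\bbQ$, only $k=0$ remains. Theorem \ref{Main} is proved.
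\qed

\begin{rmk}
\label{Rat}
Let $\gamma$ be rational, with denominator $\ell$. Then the additional components have $k\geq\ell$. Every generator of $C$ has degree at least $-1$ in $x$, and $S'(1|N)$ is perfect. So a non-zero class of degree $q>0$ in $H_{(k)}$ satisfies $q\geq\max(k,2)$, whence $q-1\geq k/2$. It follows that $H^j(\cS(N;\gamma))\cong H^j(\cL S^{2N-1})$ for all $j<\ell/2$.
\end{rmk}

\section{Appendix}

The algebras $L=K(1|N)$ with $N\leq2$ have $\nu\leq0$, so Proposition \ref{Loc} does not apply to them. We check here that $H^*(L)\cong H^*(S^3)$, with trivial action of $\mathrm{O}(N,\bbC)$. These algebras are simple, so $H^1(L)=0$. Only weight zero matters. Let $\varepsilon$ and $h$ be the generators dual to the functions $1$ and $x$.

1) For $N=0$, the cochains of weight zero are those of $\mathrm{sl}(2)=\mathrm{Span}(1,x,x^2)$, and the statement follows.

2) For $N=1$, the cone $\cN$ is empty. Lemmas \ref{Orig} and \ref{Red} give $H^*(L)\cong H^*(P)$. Let $\psi$ be dual to $x\xi$. In weight zero, $P$ has the basis
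$$
\varepsilon\eta^{-2},\qquad\varepsilon\eta^{-2}h,\qquad
\varepsilon\eta^{-1}\psi,\qquad\varepsilon\eta^{-1}\psi h,
$$
in degrees $0,1,2,3$. Since $H^0=\bbC$ and $H^1=0$, the differential from degree 1 to degree 2 is bijective. So $H^2=0$, and $H^3$ is spanned by the last element, which is fixed by $\xi\mapsto-\xi$.

3) For $N=2$, the cone consists of two copies of $\bbC^*$, and $\ad Q$ is acyclic by Section \ref{WK}. Let $h_1$ be dual to $\xi_1\xi_2$. In weight zero,
$$
P=\varepsilon\,(\eta_1\eta_2)^{-1}\Lambda(h,h_1),
$$
with dimensions $1,2,1$ in degrees $1,2,3$. Since $H^1(L)=0$, the sequence (\ref{LES}) embeds $H^1(\cN)=\bbC^2$ into $H^2(P)$. Hence the differential of $P$ vanishes in weight zero, and this embedding is onto. We get $H^2(L)=0$ and $H^j(L)\cong H^j(P)$ for $j\geq3$. The generator of $H^3$ is $\varepsilon(\eta_1\eta_2)^{-1}hh_1$. It is invariant, because an orthogonal transformation multiplies both $(\eta_1\eta_2)^{-1}$ and $h_1$ by its determinant.

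\end{document}
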